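\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}

\title[Creep law for a driven elastic line]{Creep law and energy barriers
for a driven elastic line in the KPZ class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an infinite elastic line in a quenched white-noise potential,
namely the continuum directed polymer observed at integer points. The line
evolves by heat-bath dynamics at positive temperature and is pulled by a
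uniform force $F>0$. The creep law, predicted in the 1980s, states that its
velocity behaves like $\exp(-\mathrm{const}\cdot F^{-1/4})$ as $F\to0$. We
prove this law with no logarithmic correction: almost surely, the lower and
upper asymptotic velocities lie between $\exp(-CF^{-1/4})$ and
$\exp(-cF^{-1/4})$. The proof compares the interface, by monotonicity, with
local Gibbs states. As an ingredient, we show that the free energy barriers
felt by the dynamics at length scale $\ell$ are of order $\ell^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

An elastic line in a random potential is the standard model for a domain wall
in a thin disordered magnet. At zero temperature a weak external force does
not set it in motion. At positive temperature the line can leave any
metastable state by thermal activation, and it is expected to move under every
force $F>0$, but far more slowly than linear response would suggest. The
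prediction \cite{IV,Nat,FGLV}, known as the \emph{creep law}, is
\begin{equation}\label{eq:creep}
 v(F)\approx\exp\bigl(-\mathrm{const}\cdot F^{-1/4}\bigr),\qquad F\to0 .
\end{equation}
The exponent $1/4$ was measured in magnetic films in \cite{Lem}. We refer to
\cite{CGL,Wiese} for the physical theory and to \cite{Russo} for recent
numerical work.

The heuristic behind \eqref{eq:creep} is the following. At equilibrium the
line is a directed polymer in the KPZ class: a piece of length $\ell$ wanders
by $\ell^{2/3}$ and its free energy fluctuates by $\ell^{1/3}$ \cite{HH}. When
such a piece moves to the next valley, the force does work $F\ell^{5/3}$. This
exceeds $\ell^{1/3}$ once $\ell\ge F^{-3/4}$, and the Arrhenius time
$\exp(\ell^{1/3})$ at that scale gives \eqref{eq:creep}. Two assumptions are
hidden here, and neither is part of the equilibrium theory. The first is that
the barriers between valleys scale like the free energy differences between
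them. This has been disputed, and the barrier exponent $1/2$ was proposed in
\cite{MG}. The second is that a \emph{typical} barrier at a single scale sets
the velocity, although an infinite line meets arbitrarily deep traps as well as
arbitrarily large regions where it is hardly pinned.

In this article we prove \eqref{eq:creep}, up to the value of the constant, for
the heat-bath dynamics of a line in a white-noise potential
(Theorem~\ref{th:creep}). In particular the velocity is positive for every
$F>0$, and it vanishes faster than any power of $F$.

Our starting point is the method by which Legras and Toninelli \cite{LT}
obtained the hydrodynamic limit of a two-dimensional growth process for which
sub-additivity is not available. They localize the dynamics in a box, use a
graphical construction and monotonicity to replace the interface there by a
Gibbs state adapted to the macroscopic profile, and iterate. We do the same with
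quenched polymer measures as the Gibbs states. They are used to show that the
interface cannot touch certain deterministic profiles, which play the role of
the test functions in the theory of viscosity solutions. Because of the
disorder, the local comparison now fails in a positive fraction of the boxes,
and the iteration has to run over length scales.

\subsection{Comments on the result and on earlier work}

The mathematical literature on driven interfaces in random media deals mostly
with zero temperature. Pinning at small force was proved in \cite{DDS}, and
positive velocity at large force in \cite{DS}. Criteria for ballistic motion
are given in \cite{BT} and, for geometric flows, in \cite{FI}. Bodineau and
Teixeira \cite[Sec.~5]{BT} raise the problem of a rigorous renormalization
scheme at positive temperature. Bakhtin and Chen \cite{BC} study monotonicity
and invariant measures for a Langevin dynamics of polymers. We know of no
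earlier proof of either bound in \eqref{eq:creep}, for any elastic line in a
random potential.

Several ideas used below come from elsewhere. Mikheev, Drossel and Kardar
\cite{MDK} argued, with the help of numerics, that barriers are of order
$\ell^{1/3}$ up to logarithms. They bounded barriers from below by following
the midpoint of the line, and from above by moving the line hierarchically.
Propositions~\ref{prop:pin} and \ref{prop:eq} below are rigorous,
positive-temperature counterparts of these two arguments. The second one uses
the recursive two-block method for spectral gaps \cite{Mar}. The invariance of
the disorder under shears is known in physics as statistical tilt symmetry
\cite[Sec.~2.3]{Wiese}. Pushing a monotone dynamics with a slowly moving
profile and local equilibration appears in \cite{CMT}. The principle of our
recursion, that a bad box must contain two distant bad boxes of the previous
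scale, is classical; see \cite{BT} for renormalization applied to interfaces.

We work with white noise because the equilibrium exponents are known in this
case. All that we use about the potential is listed in
Proposition~\ref{prop:known}, so the theorem holds for any potential with those
properties. For a generic short-range potential, the exponent $1/3$ in
property (3) is itself a well-known conjecture.

\subsection*{Organization of the article}
Section~\ref{sec:model} introduces the environment and the dynamics, and
Section~\ref{sec:result} contains the main theorem. Section~\ref{sec:gibbs}
gives fluctuation and relaxation estimates for the Gibbs measures. The
comparison tools are set up in Section~\ref{sec:dom}. They are applied at the
scale $F^{-3/4}$ in Section~\ref{sec:local}, and at all larger scales in
Section~\ref{sec:proof}. The letters $c,C$ denote positive absolute constants
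whose value may change from line to line.

\section{Model}\label{sec:model}

\subsection{Random environment and informal description of the dynamics}

Let $\xi$ be a white noise on $\R^2$ and let $p_r$ be the centered Gaussian
density of variance $r$. For integers $m<n$, let $Z_{m,n}(x,y)$ be the value at
$(r,y)=(n,y)$ of the solution of the stochastic heat equation
$\partial_rZ=\frac12\partial_y^2Z+Z\xi$ started from $\delta_x$ at $r=m$. This
is the partition function of a continuous elastic line in the potential $-\xi$,
with height $x$ at $m$ and height $y$ at $n$ \cite{AKQ}. Temperature, stiffness
and disorder strength have been set to one by a choice of units. Put
\begin{equation}\label{eq:X}
 X_{m,n}(x,y)=\log\frac{Z_{m,n}(x,y)}{p_{n-m}(y-x)}+\frac{n-m}{24}.
\end{equation}

We record the heights $h=(h_n)_{n\in\Z}\in\R^\Z$ of the line at the integers,
and we apply a force $F\in\R$ at each of them. The formal Hamiltonian is then
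\begin{equation}\label{eq:H}
 \sum_{n}\Bigl[\tfrac12(h_{n+1}-h_n)^2-X_{n,n+1}(h_n,h_{n+1})-Fh_n\Bigr].
\end{equation}
Each height is resampled at rate one from its conditional Gibbs law given its
two neighbors. The sequence $X=(X_{n,n+1})_{n\in\Z}$ is called the
\emph{environment}. It does not evolve in time.

The following facts are known.

\begin{Proposition}\label{prop:known}
\leavevmode
\begin{enumerate}
\item Almost surely the functions $X_{m,n}$ are finite and continuous, one has
$Z_{m,n}(x,z)=\int Z_{m,k}(x,y)Z_{k,n}(y,z)\,dy$ for $m<k<n$, and
\[
 Z_{m,n}(x,y)Z_{m,n}(x',y')\ge Z_{m,n}(x,y')Z_{m,n}(x',y)
 \qquad\text{for } x\le x',\ y\le y'.
\]
\item The fields $X_{n,n+1}$, $n\in\Z$, are i.i.d. The law of the field
$X_{m,n}$ is invariant under all translations of $(x,y)\in\R^2$, under
$(x,y)\mapsto(-x,-y)$ and under $(x,y)\mapsto(y,x)$.
\item For all integers $r\ge1$ and all $s\ge0$,
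\[
 \PP\Bigl(\sup_{x,y\in[0,r^{2/3}]}|X_{0,r}(x,y)|>sr^{1/3}\Bigr)\le Ce^{-cs}.
\]
\item On every compact interval, the processes
$u\mapsto r^{-1/3}X_{0,r}(0,r^{2/3}u)$, $r\ge1$, are tight for the uniform
topology. If $Y$ is a limit point as $r\to\infty$, the law of $Y$ minus its
chord is absolutely continuous with respect to that of a Brownian bridge.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (1) and (2) see \cite{AKQ,AJRS}, and for (4) see \cite{CH}. The tail bounds
of \cite{CG1,CG2} and the spatial modulus of continuity of
\cite[Th.~1.3]{CGH} imply that, for $r\ge1$ and $0<\delta\le1$,
\begin{gather*}
 \PP\bigl(|X_{0,r}(0,0)|>sr^{1/3}\bigr)\le Ce^{-cs},\\
 \PP\bigl(|X_{0,r}(0,\delta r^{2/3})-X_{0,r}(0,0)|>s\delta^{1/2}r^{1/3}\bigr)
 \le Ce^{-cs}.
\end{gather*}
By (2), the second bound holds for increments in either variable and at any
base point. Apply it, with $\delta=2^{-j}$ and with $(j+1)s$ in place of $s$,
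to the $O(4^j)$ edges of the $j$-th dyadic grid of $[0,r^{2/3}]^2$. Summing
over $j$ and using continuity gives (3).
\end{proof}

By (1), every $X_{m,n}$ is a function of the environment. By (2), (3) and the
Borel--Cantelli lemma, $|X_{m,n}(x,y)|$ grows at most logarithmically in
$|x|+|y|$. All the conditional Gibbs laws below can therefore be normalized.

\subsection{Graphical definition of the dynamics}

For $U\in(0,1)$, let $Q_n^F(x,z,U)$ be the $U$-quantile of the probability
density proportional to
\begin{equation}\label{eq:cond}
 y\mapsto Z_{n-1,n}(x,y)\,Z_{n,n+1}(y,z)\,e^{Fy}.
\end{equation}
Attach to each site a Poisson clock of rate one on the time axis $\R$, and to
each ring a uniform mark $U\in(0,1)$. Clocks, marks and environment are
independent, and $\PP$ denotes their joint law. When the clock of $n$ rings at a
time $t>0$ with mark $U$, we set
\begin{equation}\label{eq:update}
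 h_n(t)=Q^F_n\bigl(h_{n-1}(t-),h_{n+1}(t-),U\bigr).
\end{equation}
Almost surely, for every $t$, the sites whose clock is silent during $[0,t]$
cut $\Z$ into finite intervals. Hence \eqref{eq:update} defines a unique
right-continuous process for every initial condition.

\section{Main result: the creep law}\label{sec:result}

\begin{Theorem}\label{th:creep}
There exist $c,C,\bar F\in(0,\infty)$ such that the following holds for every
$0<F<\bar F$. Let $h$ be the dynamics at force $F$ started from $h(0)\equiv0$.
Then almost surely, for every $n\in\Z$,
\[
 e^{-CF^{-1/4}}\le\liminf_{t\to\infty}\frac{h_n(t)}t
 \le\limsup_{t\to\infty}\frac{h_n(t)}t\le e^{-cF^{-1/4}}.
\]
\end{Theorem}

\begin{Remark}
The dynamics is monotone in $F$, so the lower velocity is positive for all
$F>0$. The upper bound shows that the linear mobility is zero. We do not prove
that $h_n(t)/t$ converges, and we do not identify the constant in
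\eqref{eq:creep}.
\end{Remark}

\section{Gibbs measures: fluctuations and relaxation}\label{sec:gibbs}

In this section $F=0$. Let $I$ be an interval of $\Z$ of length $r\ge2$ (the
length is the distance between the endpoints). Let $\mu_I^{x,y}$ be the Gibbs
measure associated with \eqref{eq:H} on $I$, with the two end heights fixed to
$x$ and $y$. It is a Markov field. We write
$\Delta h_n=h_{n+1}+h_{n-1}-2h_n$, and $\|\cdot\|$ is the maximum norm over the
interior sites of $I$.

\subsection{Good environments}

We build a binary tree of intervals with root $I$. If $J=[n_0,n_3]$ has length
at least $3$, put
\[
 j=\lfloor(n_3-n_0)/3\rfloor,\qquad n_1=n_0+j,\qquad n_2=n_3-j ,
\]
and let the children of $J$ be $J_1=[n_0,n_2]$ and $J_2=[n_1,n_3]$. If $J$ has
length $2$, it is a leaf, and $n_1=n_2$ is its midpoint. In both cases we call
$n_0,\dots,n_3$ the marked points of $J$.

The $2^k$ intervals of generation $k$ have a common length $r_k$, with
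\[
 (2/3)^kr\le r_k\le(4/5)^kr .
\]
Distinct marked points of such an interval are at distance at least $r_k/5$.
The leaves form the last generation $k_*\le C\log r$. Every interior site of
$I$ is the midpoint of a leaf.

\begin{Definition}\label{def:good}
For $s\ge1$, let $\G(I,s)$ be the event that, for every $k$, every pair $m<n$
of marked points of an interval of generation $k$, and all $x,y\in\R$,
\[
 |X_{m,n}(x,y)|\le C_0\Bigl(\frac{19}{20}\Bigr)^kr^{1/3}
 \Bigl[s+\log\Bigl(2+\frac{|x|+|y|}{r^{2/3}}\Bigr)\Bigr].
\]
\end{Definition}

\begin{Lemma}\label{lem:good}
The constant $C_0$ can be fixed so that $\PP(\G(I,s)^c)\le e^{-s}$ for all $I$
and all $s\ge1$.
\end{Lemma}

\begin{proof}
Take a pair $m<n$ in generation $k$ and an integer $j\ge0$. The square
$\{|x|,|y|\le2^jr^{2/3}\}$ is covered by $C4^j2^k$ squares of side
$(n-m)^{2/3}$. By Proposition~\ref{prop:known}(2)--(3), the probability that
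$|X_{m,n}|$ exceeds $K(s+k+j)r_k^{1/3}$ on it is at most
$C4^j2^ke^{-cK(s+k+j)}$. There are at most $6\cdot2^k$ pairs in generation $k$,
so the total probability is at most $e^{-s}$ if $K$ is a large constant. It
remains to note that $(k+1)r_k^{1/3}\le C(19/20)^kr^{1/3}$.
\end{proof}

\subsection{Fluctuations and a weak Poincar\'e inequality}

Let $\Var_n$ denote the conditional variance given all heights except $h_n$.
The dynamics in $I$ with frozen end heights is reversible for
$\mu=\mu_I^{x,y}$, and its Dirichlet form is
$\mathcal D(f)=\sum_n\mu(\Var_nf)$.

\begin{Proposition}\label{prop:eq}
There are constants $c_0,C,\omega_0>0$ with the following property. Assume that
$\G(I,s)$ holds, that $\omega\ge\max(s,\omega_0)$ and that
$|x|,|y|\le\omega^2r^{2/3}$. Put
\[
 \mu=\mu_I^{x,y},\qquad\varepsilon=e^{-c_0\omega^2r^{1/3}},\qquad
 \Gamma=e^{Cr^{1/3}(s+\log\omega)},
\]
and let $\bar h$ be the affine function on $I$ with end values $x,y$. Then
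\begin{equation}\label{eq:tube}
 \mu\bigl(\|h-\bar h\|>\omega r^{2/3}\ \text{ or }\
 \|\Delta h\|>\omega r^{5/12}\bigr)\le\varepsilon .
\end{equation}
Moreover, every measurable $f$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:poinc}
 \Var_\mu f\le\Gamma\,\bigl(\mathcal D(f)+\varepsilon\bigr).
\end{equation}
\end{Proposition}

Both claims come from an estimate on a single interval $J$ of generation $k$.
Condition $\mu$ on the heights outside the interior of $J$. Let $u\in\R^2$ be
the displacement of $(h_{n_1},h_{n_2})$ from the chord joining
$(n_0,h_{n_0})$ to $(n_3,h_{n_3})$, and let $|u|$ be its maximum norm. Call
$\nu$ the conditional law of $u$, and $\gamma$ its law when $X\equiv0$. Thus
$\gamma$ is a centered Gaussian law with variances at most $r_k/4$. If $J$ is
not a leaf, its correlation coefficient is $(n_1-n_0)/(n_3-n_1)\le1/2$. Set
\[
 \delta_k=\tfrac1{10}\bigl(\tfrac9{10}\bigr)^k\omega r^{2/3},\qquad
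 M_k=C\bigl(\tfrac{19}{20}\bigr)^kr^{1/3}(s+\log\omega).
\]

\begin{Lemma}\label{lem:step}
In the setting of Proposition~\ref{prop:eq}, suppose that
$|h_{n_0}|,|h_{n_3}|\le2\omega^2r^{2/3}$. Then $\nu(|u|>\delta_k)$ and
$\gamma(|u|>\delta_k)$ are at most $4^{-k-1}\varepsilon$, and
$|\log(d\nu/d\gamma)|\le1+M_k$ on $\{|u|\le\delta_k\}$.
\end{Lemma}

We first deduce the proposition, and then prove the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:eq}]
\emph{Proof of \eqref{eq:tube}.} Say that an interval of generation $k$ is
violated if $|u|>\delta_k$. Note that $\sum_k\delta_k\le\omega r^{2/3}$. If no
interval of generation smaller than $k$ is violated, the end heights of the
intervals of generation $k$ are therefore within $\omega r^{2/3}$ of $\bar h$,
and Lemma~\ref{lem:step} applies to them. So the probability that some interval
is violated is at most $\sum_k2^k4^{-k-1}\varepsilon\le\varepsilon$. If none is
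violated, then $\|h-\bar h\|\le\omega r^{2/3}$ and
$\|\Delta h\|\le2\delta_{k_*}$. Finally
$(9/10)^{k_*}\le(2/3)^{k_*/4}\le(2/r)^{1/4}$, which gives
$2\delta_{k_*}\le\omega r^{5/12}$.

\smallskip
\emph{Proof of \eqref{eq:poinc}.} Let $E_J$ and $\Var_J$ be the expectation and
the variance given the heights outside the interior of $J$, and put
$v_J=\mu(\Var_Jf)$. We claim that if $J$ belongs to generation $k<k_*$, then
\begin{equation}\label{eq:two}
 v_J\le Ce^{2M_k}\,(v_{J_1}+v_{J_2}+\varepsilon).
\end{equation}
By \eqref{eq:tube}, the end heights that do not satisfy the hypothesis of
Lemma~\ref{lem:step} contribute at most $\varepsilon$ to $v_J$. Fix an outside
configuration that satisfies it, and put $f_i=E_{J_i}f$. Then
\begin{equation}\label{eq:a}
\begin{split}
 \Var_Jf&=E_J\Var_{J_2}f+\Var_Jf_2,\\
 E_J(f_1-f_2)^2&\le2E_J\Var_{J_1}f+2E_J\Var_{J_2}f .
\end{split}
\end{equation}
Inside $J$, the function $f_2$ depends only on the heights in $(n_0,n_1]$, and
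$f_1$ only on those in $[n_2,n_3)$. By the Markov property they are independent
given $u$. Their conditional means $\bar f_2$ and $\bar f_1$ are functions of
$h_{n_1}$ alone and of $h_{n_2}$ alone, respectively. Hence
\begin{equation}\label{eq:b}
\begin{split}
 \Var_Jf_2&=E_J(f_2-\bar f_2)^2+\Var_\nu\bar f_2,\\
 E_J(f_1-f_2)^2&\ge E_J(f_2-\bar f_2)^2+\nu\bigl((\bar f_1-\bar f_2)^2\bigr).
\end{split}
\end{equation}
The maximal correlation of a Gaussian pair is the absolute value of its
correlation coefficient \cite{Geb}. Thus
$\Var_\gamma\bar f_2\le\frac43\gamma((\bar f_1-\bar f_2)^2)$. All our functions
take values in $[0,1]$, so with $\kappa=e^{1+M_k}$ two applications of
Lemma~\ref{lem:step} give
\[
 \Var_\nu\bar f_2\le\varepsilon+\kappa\Var_\gamma\bar f_2
 \le\varepsilon+\tfrac43\kappa
 \Bigl[\varepsilon+\kappa\,\nu\bigl((\bar f_1-\bar f_2)^2\bigr)\Bigr].
\]
Together with \eqref{eq:a} and \eqref{eq:b}, this proves \eqref{eq:two}.

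Let $m_k$ be the maximum of $v_J+\varepsilon$ over generation $k$. Then
$m_k\le Ce^{2M_k}m_{k+1}$ and $m_{k_*}\le\mathcal D(f)+\varepsilon$. Since
$k_*+\sum_kM_k\le Cr^{1/3}(s+\log\omega)$, we obtain \eqref{eq:poinc}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By Proposition~\ref{prop:known}(1) we have $d\nu/d\gamma=e^V/\gamma(e^V)$,
where $V$ is the sum of $X_{m,n}(h_m,h_n)$ over consecutive distinct marked
points of $J$. On $\G(I,s)$, if the constant in $M_k$ is large enough, then
$|V|\le M_k/2$ on $\{|u|\le\delta_k\}$. Moreover, for every $u$,
\[
 |V(u)|\le M_0+C|u|r^{-1/3}\le M'+\frac{|u|^2}{2r_k},
 \qquad M'=C'r^{1/3}(s+\log\omega).
\]
The variances under $\gamma$ are at most $r_k/4$. Hence
$\gamma(e^{|u|^2/r_k})\le3$, and $\gamma(e^V)\ge e^{-M'-1/4}$ by Jensen's
inequality. It follows that
\[
 \nu(|u|>\delta_k)\le4\exp\Bigl(2M'-\frac{\delta_k^2}{2r_k}\Bigr),
 \qquad\text{while}\qquad
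 \frac{\delta_k^2}{2r_k}\ge\frac{\omega^2r^{1/3}}{200}\Bigl(\frac{81}{80}\Bigr)^k .
\]
The same bound holds for $\gamma$. Since $s\le\omega$, it is at most
$4^{-k-1}\varepsilon$ when $c_0=1/500$ and $\omega_0$ is large. In particular
both measures give mass at least $3/4$ to $\{|u|\le\delta_k\}$. The oscillation
of $V$ on this set is at most $M_k$, and the bound on the density follows.
\end{proof}

\subsection{Two consequences for the dynamics}

Run the dynamics in $I$ with frozen end heights, from an initial law whose
density with respect to $\mu$ is at most $K$. Each update preserves $\mu$.
Counting the rings, we get for every set $B$ of configurations
\begin{equation}\label{eq:visit}
 \operatorname{Prob}(\text{the process visits $B$ within time $t$})
 \le K(1+rt)\,\mu(B).
\end{equation}
Next, let $P_t$ be the semigroup and let $f$ take values in $[0,1]$. Since
$\frac d{dt}\Var_\mu P_tf=-2\mathcal D(P_tf)$, inequality \eqref{eq:poinc}
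gives $\Var_\mu P_tf\le e^{-2t/\Gamma}+\Gamma\varepsilon$. So, under the
hypotheses of Proposition~\ref{prop:eq}, the total variation distance to $\mu$
after time $t$ is at most
\begin{equation}\label{eq:tv}
 K\bigl(e^{-2t/\Gamma}+\Gamma\varepsilon\bigr)^{1/2}.
\end{equation}

\section{Stochastic domination, shear invariance, test profiles}\label{sec:dom}

\subsection{Stochastic domination}

By Proposition~\ref{prop:known}(1), the density \eqref{eq:cond} has a monotone
likelihood ratio in each of $x$, $z$ and $F$. Hence $Q_n^F(x,z,U)$ is
non-decreasing in these three variables.

\begin{Definition}
Let $I$ be a finite interval. A right-continuous step function
$h:[\tau,t]\to\R^I$ is a \emph{supersolution} at force $F$ if, for each
interior site $n$, the height $h_n$ changes only when the clock of $n$ rings,
and \eqref{eq:update} holds with ``$\ge$'' at every such ring in $(\tau,t]$.
\emph{Subsolutions} are defined with ``$\le$''.
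\end{Definition}

\begin{Lemma}\label{lem:comp}
Let $\eta$ be a subsolution and $h$ a supersolution on $I\times[\tau,t]$, at
the same force. Suppose that $\eta(\tau)\le h(\tau)$, and that $\eta\le h$ at
the endpoints of $I$ during $[\tau,t)$. Then $\eta\le h$ at all interior sites
during $[\tau,t]$.
\end{Lemma}

\begin{proof}
There are finitely many rings. Each preserves the order, because $Q_n^F$ is
monotone.
\end{proof}

\subsection{Shear invariance}

Given a deterministic $g:\Z\to\R$, define the sheared environment
\[
 X^g_{n,n+1}(x,y)=X_{n,n+1}(x+g_n,y+g_{n+1}).
\]
By Proposition~\ref{prop:known}(2), $X^g$ has the same law as $X$. Substitute
$h=g+\tilde h$ in \eqref{eq:H} and sum by parts. Up to a constant, the result
is the Hamiltonian of $\tilde h$ in the environment $X^g$, with force
$F+\Delta g_n$ at site $n$. Therefore:
\begin{equation}\label{eq:shear}
\begin{gathered}
 \text{the map $h\mapsto h-g$ sends Gibbs measures and (sub-, super-)solutions}\\
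 \text{for $(X,F)$ to those for $(X^g,F+\Delta g)$, with the same clocks and marks.}
\end{gathered}
\end{equation}

\subsection{Test profiles}

A \emph{test profile} is a deterministic function $\Phi_n(t)=g_n+at$. The next
definition says that an interface lying above $\Phi$ cannot touch it for the
first time at a given point.

\begin{Definition}\label{def:prot}
Let $R\ge1$ be an integer and $H>0$. The profile $\Phi$ is
\emph{$(R,H)$-protected} at $(n,t)$, at force $F$, if the following holds for
every $\tau<t$. Every supersolution $h$ on $[n-R,n+R]\times[\tau,t]$ such that
\[
 h(\tau)\ge\Phi(\tau)+H\qquad\text{and}\qquad
 h(t')\ge\Phi(t')\ \text{ for all }t'\in[\tau,t)
\]
satisfies $h_n(t)>\Phi_n(t)$.
\end{Definition}

Protection is preserved when $R$, $H$ or $F$ increases. It depends only on the
clocks, marks and environment inside $[n-R,n+R]$. To avoid questions of
measurability, probabilities of failure of protection are understood as outer
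probabilities. For conditions that depend on disjoint sets of independent
variables, the outer probability of the intersection is at most the product of
the outer probabilities.

\begin{Lemma}[First contact]\label{lem:contact}
Let $\Lambda$ be a finite interval, $\Lambda^+$ its $R$-neighborhood, and $h$ a
supersolution on $\Lambda^+\times[\tau,t]$. Assume that
\begin{itemize}
\item $h(\tau)\ge\Phi(\tau)+H$ on $\Lambda^+$;
\item $h\ge\Phi$ on $(\Lambda^+\setminus\Lambda)\times[\tau,t)$;
\item $\Phi$ is $(R,H)$-protected at every point of $\Lambda\times(\tau,t]$.
\end{itemize}
Then $h>\Phi$ on $\Lambda\times[\tau,t]$.
\end{Lemma}

\begin{proof}
Otherwise, by right-continuity, there is a first time $t'>\tau$ at which
$h_n(t')\le\Phi_n(t')$ for some $n\in\Lambda$. This contradicts protection at
$(n,t')$.
\end{proof}

Protection will be obtained from a process localized in a block.

\begin{Lemma}[Local comparison]\label{lem:test}
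Let $T,T'>0$, and let $\eta$ be a subsolution on $[-r,r]\times[-T,T']$. Assume
that
\begin{enumerate}
\item[(a)] $\eta\le\Phi$ at time $-T$, and at the sites $\pm r$ at all times;
\item[(b)] $\eta\le\Phi+H$ everywhere;
\item[(c)] $\eta>\Phi$ on $[-r/2,r/2]\times[0,T']$.
\end{enumerate}
Then $\Phi$ is $(2r,H)$-protected on $[-r/2,r/2]\times[0,T']$.
\end{Lemma}

\begin{proof}
Let $(n,t)$ be such a point, and let $h,\tau$ be as in
Definition~\ref{def:prot}. At time $\max(\tau,-T)$ we have $h\ge\eta$, by (a)
if $\tau\le-T$ and by (b) otherwise. At the sites $\pm r$ we have
$h\ge\Phi\ge\eta$ before time $t$. Lemma~\ref{lem:comp} and (c) give
$h_n(t)\ge\eta_n(t)>\Phi_n(t)$.
\end{proof}

\section{Estimates at the creep scale}\label{sec:local}

\subsection{Units and statements}

Fix an integer $\ell\ge1$ and $D\in(0,1]$. Our units of force, time and
velocity are
\begin{equation}\label{eq:units}
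 f_*=\ell^{-4/3},\qquad T_*=e^{D\ell^{1/3}},\qquad a_*=\ell^{2/3}/T_* .
\end{equation}
For a multiple $L$ of $\ell$ put $T(L)=(L/\ell)^2T_*$, so that
\begin{equation}\label{eq:scal}
 a_*T(L)=f_*L^2 .
\end{equation}
A translate of $[-L,L]\times[0,T(L)]$ is called an \emph{$L$-box}.

\begin{Definition}
We denote by $\pi(F,a,L,H)$ the probability that the profile $\Phi_n(t)=at$
fails to be $(2L,H)$-protected, at force $F$, at some point of
$[-L,L]\times[0,T(L)]$.
\end{Definition}

\begin{Remark}\label{rem:shear}
Consider any $L$-box and any profile $g_n+at$. Suppose that
$F'+\Delta g_n\ge F$ at all sites within distance $2L$ of the box. Then the
probability that this profile fails to be $(2L,H)$-protected in the box, at
force $F'$, is at most $\pi(F,a,L,H)$. This follows from \eqref{eq:shear},
monotonicity in the force and translation invariance.
\end{Remark}

We call a velocity $a$ \emph{admissible} in either of two cases:
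\[
 \text{(i)}\quad D=1\ \text{ and }\ a\in[a_*/2,a_*];\qquad\qquad
 \text{(ii)}\quad a\in[-2a_*,-a_*].
\]
The first proposition says that a force much larger than $f_*$ keeps the line
ahead of a profile that moves at an admissible velocity. It is essential that
$A$ may be arbitrarily large compared with $\ell$.

\begin{Proposition}\label{prop:drive}
There are absolute constants $C_1\ge12$ and $\bar A$ such that, for all
$A\ge\bar A$, all $\ell$ and $D$, and every admissible $a$,
\[
 \pi\bigl(Af_*,\,a,\,\ell,\,C_1A\ell^{2/3}\bigr)\le\exp(-A^{1/25}).
\]
\end{Proposition}

The second one says that the line resists a \emph{downward} force of order
$f_*$ for a time that is exponential in $\ell^{1/3}$.

\begin{Proposition}\label{prop:pin}
If $\bar A$ is large enough, then for every $A\ge\bar A$ there exist
$D\in(0,1]$ and $\ell_0$ such that, for all $\ell\ge\ell_0$,
\[
 \pi\bigl(-Af_*,\,-a_*,\,\ell,\,C_1A\ell^{2/3}\bigr)\le\exp(-A^{1/25}).
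\]
\end{Proposition}

In both proofs $\Phi_n(t)=at$, and we apply Lemma~\ref{lem:test} with $T'=T_*$
on a block $I=[-r,r]$, where $r\le\ell$. We use the notation
\[
 \varphi=Af_*,\qquad w=\varphi r^2,\qquad
 q_n=\tfrac12\varphi\,(r^2-n^2).
\]
Note that $\Delta q=-\varphi$, that $0\le q\le w/2$ on $I$, and that
$q_n\ge3w/8$ for $|n|\le r/2$. The initial state of the comparison process
$\eta$ is sampled with extra randomness. This is harmless, since
Lemma~\ref{lem:test} only requires that a suitable $\eta$ exists.

\subsection{Proof of Proposition~\ref{prop:drive}}

Take $r=\lceil\ell A^{-1/4}\rceil$ in case (i), and $r=\ell$ in case (ii). Put
$\sigma=wr^{-2/3}$ and $\Theta=\sigma^2r^{1/3}=\varphi rw$. Since
$A^{-1/4}\le r/\ell\le1$, we have
\begin{equation}\label{eq:ranges}
 A^{2/3}\le\sigma\le A,\qquad A^{1/2}\le w\ell^{-2/3}\le A,\qquad
 A^{5/4}\le\Theta\ell^{-1/3}\le A^2 .
\end{equation}
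Let $b=-w/5$. Denote by $\mu^\varphi$ and $\mu^0$ the Gibbs measures on $I$
with both end heights equal to $b$, at force $\varphi$ and at force $0$. The
shears by $b+q$ and by $b$, respectively, turn them into $\mu_I^{0,0}$.

We assume that $\G(I,s)$ holds in both sheared environments, with
$s=A^{1/24}$. By Lemma~\ref{lem:good} this fails with probability at most
$2e^{-s}$. For $\alpha\ge1/10$ we may apply Proposition~\ref{prop:eq} with
$\omega=\alpha\sigma/2$. We obtain, with $c_1=c_0/4$,
\begin{equation}\label{eq:tubes}
 \mu^\varphi(\|h-b-q\|>\alpha w)\le e^{-c_1\alpha^2\Theta},\qquad
 \mu^0(\|h-b\|>\alpha w)\le e^{-c_1\alpha^2\Theta}.
\end{equation}
Let $S^\varphi=\{\|h-b-q\|\le w/10\}$ and $S^0=\{\|h-b\|\le w/10\}$. On both
sets $\|h\|\le w/2$. On $S^0$ we have $h\le-w/10$, and on $S^\varphi$ we have
$h_n\ge3w/40$ for $|n|\le r/2$.

Below we always have $T_*\le T\le AT_*$. By \eqref{eq:ranges}, for any fixed
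$c>0$ and all large $A$,
\begin{equation}\label{eq:thermal}
 (1+4rT)\,e^{-c\Theta}\le e^{-A},\qquad\text{uniformly in $\ell$ and $D$}.
\end{equation}

\smallskip
\emph{Case (ii).} Let $T=AT_*$, and let $\eta$ be the stationary dynamics with
law $\mu^\varphi$. By \eqref{eq:visit}, \eqref{eq:tubes} and
\eqref{eq:thermal}, it stays in $S^\varphi$ during $[-T,T_*]$, except with
probability $e^{-A}$. Here $w=A\ell^{2/3}$. So $\Phi(-T)\ge w$, while
$\Phi\ge-2\ell^{2/3}\ge b$ on $[-T,T_*]$ and $\Phi\le0$ on $[0,T_*]$.
Conditions (a)--(c) of Lemma~\ref{lem:test} follow, with $H=w$.

\smallskip
\emph{Case (i).} Now the comparison process must start below $\Phi$ and
overtake it. Let $T=A^{1/4}T_*$, so that
$|\Phi|\le A^{1/4}\ell^{2/3}\le w/20$ on $[-T,T_*]$. Let $\eta$ be the dynamics
at force $\varphi$ with end heights $b$, started at time $-T$ from
$\mu^0(\,\cdot\,|S^0)$. Then (a) holds. We have
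\[
 \frac{d\mu^0}{d\mu^\varphi}
 =\frac{e^{-\varphi\sum_nh_n}}{\mu^\varphi(e^{-\varphi\sum_nh_n})},
\]
where the sums run over the interior of $I$. On $S^0\cup S^\varphi$ we have
$|\varphi\sum_nh_n|\le\Theta$, and $\mu^0(S^0),\mu^\varphi(S^\varphi)\ge1/2$.
Hence the initial law has density at most $K=4e^{2\Theta}$ with respect to
$\mu^\varphi$.

Fix $\alpha\ge10$ with $c_1\alpha^2\ge8$, and put $C_1=\alpha+2$. By
\eqref{eq:visit}, \eqref{eq:tubes} and \eqref{eq:thermal}, we have
$\eta\le(\alpha+1)w$ throughout $[-T,T_*]$, except with probability $4e^{-A}$.
This gives (b) with $H=C_1w$.

We claim that the law of $\eta(0)$ is within total variation distance
$\exp(-A^{1/4})$ of $\mu^\varphi$. If $r=1$, a single ring brings the process
to equilibrium, and the distance is at most $e^{-T}$. If $r\ge2$, then
$\ell>A^{1/4}$ and $r\le2\ell A^{-1/4}$. In this case we use \eqref{eq:tv} with
$\omega=\alpha\sigma/2$, so that $\varepsilon\le e^{-8\Theta}$. For large $A$,
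\[
 \log\Gamma\le C\ell^{1/3}A^{-1/12}\bigl(A^{1/24}+\log(\alpha A)\bigr)
 \le\tfrac12\ell^{1/3}\le\Theta .
\]
Also $\Theta\le A^2\ell^{1/3}\le\ell^9$, and $\ell$ is large because $A$ is.
Since $D=1$, we get $T/\Gamma\ge\exp(\ell^{1/3}/2)\ge4\Theta$. The distance is
therefore at most
\[
 4e^{2\Theta}\bigl(e^{-8\Theta}+e^{-7\Theta}\bigr)^{1/2}\le e^{-\Theta},
\]
which proves the claim. As in case (ii), it follows that $\eta$ stays in
$S^\varphi$ during $[0,T_*]$, except with probability
$\exp(-A^{1/4})+e^{-A}$. Since $3w/40>w/20$, this gives (c).

\smallskip
In both cases $\Phi$ is $(2\ell,C_1A\ell^{2/3})$-protected on
$[-r/2,r/2]\times[0,T_*]$, except with probability $3\exp(-A^{1/24})$. At most
$4A^{1/4}$ translates of $[-r/2,r/2]$ cover the sites of $[-\ell,\ell]$, and a
union bound concludes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:pin}}

We hook the midpoint of the comparison process on a local trap that lies far
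above its equilibrium position. Take
\[
 r=\ell,\qquad b=-\ell^{2/3},\qquad T=12AT_*,
\]
so that $w=Ar^{2/3}$. After the shear by $b-q$, the force $-\varphi$ becomes
$0$ and end heights equal to $b$ become $0$. We work in the sheared
environment, which we still call $X$, and we put $\mu=\mu_I^{0,0}$. We assume
that $\G(J,A)$ holds for $J=[-r,0]$, $[0,r]$ and $I$. This fails with
probability at most $3e^{-A}$.

Under $\mu$, the variable $r^{-2/3}h_0$ has density proportional to
$\exp(r^{1/3}W_r(u))$, where
\[
 W_r(u)=r^{-1/3}\bigl[X_{-r,0}(0,r^{2/3}u)+X_{0,r}(r^{2/3}u,0)\bigr]-u^2 .
\]
Let $\mathcal T_D$ be the set of continuous functions $W$ on $[10A,11A]$ for
which there are $10A\le u_1<u_2\le11A-D$ with
\begin{equation}\label{eq:trap}
 \max_{[u_1,u_1+D]}W+2D<\min_{[u_2,u_2+D]}W .
\end{equation}
The following lemma is proved at the end of the section.

\begin{Lemma}\label{lem:trap}
For every $A$ there is $D\in(0,1]$ such that
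$\PP(W_r\notin\mathcal T_D)\le e^{-A}$ for all large $r$.
\end{Lemma}

Fix this $D$, assume that $W_r\in\mathcal T_D$, and take $u_1,u_2$ as in
\eqref{eq:trap}. Define
\begin{align*}
 S&=\{u_1\le r^{-2/3}h_0\le11A\},&
 B_1&=\{u_1\le r^{-2/3}h_0\le u_1+D\},\\
 B_2&=\{|\Delta h_0|>2r^{7/12}\},&
 B_3&=S\cap\Bigl\{\max_n\bigl|h_n-(1-|n|/r)h_0\bigr|>w\Bigr\}.
\end{align*}
We need four estimates.
\begin{itemize}
\item By \eqref{eq:trap}, $\mu(B_1)\le e^{-2Dr^{1/3}}\mu(S)$.
\item By \eqref{eq:tube} on $I$ with $\omega=r^{1/6}$, we have
$\mu(B_2)\le e^{-c_0r^{2/3}}$ for large $r$.
\item Condition on $h_0$ and apply \eqref{eq:tube} with $\omega=A$ on each half
of $I$. This gives $\mu(B_3)\le2e^{-c_0A^2r^{1/3}}\mu(S)$.
\item By Definition~\ref{def:good},
$|W_r(u)+u^2|\le2C_0(A+\log(2+|u|))$ for all $u$. Hence
$\mu(S)\ge De^{-CA^2r^{1/3}}$.
\end{itemize}

Let $\tilde\eta$ be the heat-bath dynamics for the measure
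$\mu(\,\cdot\,|h_0\le11w)$, built from the same clocks and marks, and started
at time $-T$ from $\mu(\,\cdot\,|S)$. Conditioning on $h_0\le11w$ lowers the
quantiles, so $\tilde\eta$ is a subsolution. The argument for \eqref{eq:visit}
applies to it. Thus the probability that it visits $B=B_1\cup B_2\cup B_3$
during $[-T,T_*]$ is at most
\[
 \bigl(1+26Ar\,e^{Dr^{1/3}}\bigr)\frac{\mu(B)}{\mu(S)} .
\]
If $c_0A^2\ge2$, the four estimates show that this is at most $e^{-A}$ for all
large $r$.

Suppose that $B$ is not visited. The neighbors of $0$ do not move when
$\tilde\eta_0$ jumps. Since $B_2$ is avoided, each jump has size at most
$2r^{7/12}$, which is less than $Dr^{2/3}$ for large $r$. So $\tilde\eta_0$
cannot cross the interval that defines $B_1$, and $\tilde\eta$ remains in
$S\setminus B_3$.

Now undo the shear. The process $\eta=b-q+\tilde\eta$ is a subsolution at force
$-\varphi$ with end heights $b$. At all times it satisfies
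\[
 \eta\le b+12w,\qquad\text{and}\qquad
 \eta_n\ge b-\tfrac w2+5w-w>0\quad\text{for }|n|\le r/2 .
\]
On the other hand $\Phi(-T)=12w$, while $\Phi\ge b$ on $[-T,T_*]$ and
$\Phi\le0$ on $[0,T_*]$. Lemma~\ref{lem:test} applies with $H=12w$. Three
translates of $[-r/2,r/2]$ cover $[-\ell,\ell]$, so the total probability of
failure is at most $15e^{-A}\le\exp(-A^{1/25})$. \qed

\begin{proof}[Proof of Lemma~\ref{lem:trap}]
The sets $\mathcal T_D$ are open. As $D\downarrow0$ they increase to the
complement of the set of non-increasing functions. If the lemma fails, there
are $D_j\to0$ and $r_j\to\infty$ with
$\PP(W_{r_j}\notin\mathcal T_{D_j})>e^{-A}$. By
Proposition~\ref{prop:known}(2) and (4), a subsequence of $W_{r_j}$ converges
in law to $W(u)=Y(u)+Y'(u)-u^2$, where $Y,Y'$ are independent limit points as
in (4). By the portmanteau theorem, $\PP(W\notin\mathcal T_D)\ge e^{-A}$ for
every $D$. So $W$ is non-increasing with positive probability.

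In particular, given $Y'$, the process $Y$ minus its chord lies with positive
probability in a fixed translate of the space of functions of bounded
variation. By (4), the same is then true of a Brownian bridge. The difference
of two independent Brownian bridges would thus have bounded variation with
positive probability, which is false.
\end{proof}

\section{Proof of Theorem~\ref{th:creep}}\label{sec:proof}

\subsection{Recursion}

The estimates of Section~\ref{sec:local} fail in a small but positive fraction
of the boxes. To pass a region where they fail, we make the test profile
strongly convex there. By shear invariance this acts as a large additional
force, and Proposition~\ref{prop:drive} applies. The convexity is paid for by a
slight concavity spread over a much longer interval.

\begin{Proposition}\label{prop:rec}
Let $A$ be an integer larger than a suitable absolute constant. Let $L$ be a
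multiple of $\ell$, let $F\ge-Af_*$, and let $a$ be admissible. Put
\[
 L'=A^2L,\qquad F'=F+1440f_*/A,\qquad a'=a-360a_*/A .
\]
Then
\[
 \pi(F',a',L',f_*L'^2)\le CA^{20}\,\pi(F,a,L,C_1Af_*L^2)^2
 +C(L'/\ell)^4\exp(-A^{1/25}).
\]
\end{Proposition}

\begin{proof}
Write $N=A^2$, $T'=T(L')$, $H=C_1Af_*L^2$ and $\pi=\pi(F,a,L,H)$. Put
\[
 E=120f_*L'^2/A,\qquad\lambda=6E/L'^2 .
\]
Then $F'=F+2\lambda$, and $(a-a')T'=3E$ by \eqref{eq:scal}. For large $A$ we
also have $H\le E$ and $6E\le f_*L'^2$. For integers $|i|\le N$ and
$|j|\le3N$, define
\[
 \psi^j_n=Af_*\sum_{m:\,|m-jL|\le8L}|n-m|,\qquad
 \Psi^{i,j}_n(t)=at+E+\psi^j_n-\lambda(n-iL)^2 .
\]
For $|n|\le3L'$ we have $0\le\psi^j_n\le Af_*\cdot17L\cdot7L'\le E$. Moreover
\begin{equation}\label{eq:force}
 F'+\Delta\Psi^{i,j}_n=F+2Af_*\mathbf 1_{\{|n-jL|\le8L\}} .
\end{equation}

\emph{Step 1: choice of $j$.} For $|k|\le3N$, call $k$ \emph{bad} if one of the
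profiles $\Psi^{i,j}$ fails to be $(2L,H)$-protected, at force $F'$, somewhere
in $[kL-L,kL+L]\times[-T',T']$. There are at most $21N^2$ profiles, and this
region is a union of $2N^2$ $L$-boxes. By \eqref{eq:force} and
Remark~\ref{rem:shear}, $k$ is bad with probability at most $42N^4\pi$. Indices
at distance at least $6$ involve disjoint sets of random variables. So, except
with probability $CN^{10}\pi^2$, all bad indices are within distance $5$ of a
single index $j_0$.

Next, the right-hand side of \eqref{eq:force} is at least $Af_*$ when
$|n-jL|\le8L$. Cover $[jL-6L,jL+6L]\times[-T',T']$ by $\ell$-boxes contained in
it, and apply Remark~\ref{rem:shear} and Proposition~\ref{prop:drive}. Except
with probability $C(L'/\ell)^4\exp(-A^{1/25})$, for all $i$ and $j$ the profile
$\Psi^{i,j}$ is $(2L,H)$-protected in this region.

Outside these two exceptional events, for every $i$ the profile $\Psi^{i,j_0}$
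is $(2L,H)$-protected on the whole of $[-3L',3L']\times[-T',T']$.

\smallskip
\emph{Step 2: protection at scale $L'$.} Let
$(n_0,t_0)\in[-L',L']\times[0,T']$. Let $h$ be a supersolution at force $F'$ on
$[n_0-2L',n_0+2L']\times[\tau,t_0]$ such that
\[
 h(\tau)\ge a'\tau+f_*L'^2,\qquad h(t)\ge a't\quad\text{for }t\in[\tau,t_0).
\]
We must show that $h_{n_0}(t_0)>a't_0$. Choose $i$ with $|n_0-iL|\le L$ and put
$\Psi=\Psi^{i,j_0}$. Then
\begin{equation}\label{eq:diff}
 \Psi_n(t)-a't=3E\,t/T'+E+\psi^{j_0}_n-\lambda(n-iL)^2 .
\end{equation}
We apply Lemma~\ref{lem:contact} to $\Psi$, with $R=2L$ and
$\Lambda=\{|n-n_0|\le2L'-2L\}$, starting at time $\max(\tau,-T')$. Protection
was obtained in Step~1. The other hypotheses are checked as follows.
\begin{itemize}
\item If $\tau\le-T'$, we use that \eqref{eq:diff} is at most $-E\le-H$ at time
$-T'$.
\item If $\tau>-T'$, we use that \eqref{eq:diff} is at most
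$5E\le f_*L'^2-H$ at time $\tau$.
\item On $\Lambda^+\setminus\Lambda$ we have $|n-iL|\ge L'$, so \eqref{eq:diff}
is at most $5E-6E<0$.
\end{itemize}
The lemma gives $h_{n_0}(t_0)>\Psi_{n_0}(t_0)$. At $(n_0,t_0)$ the quantity
\eqref{eq:diff} is at least $E-\lambda L^2\ge0$, and the proof is complete.
\end{proof}

Iterating, we turn an estimate at scale $\ell$ into a bound on the velocity.

\begin{Proposition}\label{prop:vel}
There is an integer $A\ge\bar A$, independent of $\ell$ and $D$, with the
following property. Let $F_0\ge-Af_*$. Let $a_0=-a_*$, or else $a_0=a_*$ and
$D=1$. Suppose that
\[
 \pi(F_0,a_0,\ell,C_1A\ell^{2/3})\le\exp(-A^{1/25}).
\]
Then for every $F\ge F_0+3f_*$, the dynamics at force $F$ started from $0$
satisfies
\[
 \liminf_{t\to\infty}\frac{h_0(t)}t\ge a_0-\frac{a_*}2\qquad\text{almost surely.}
\]
\end{Proposition}

\begin{proof}
Put $A_k=2^kA$ and $L_0=\ell$, and define
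\begin{gather*}
 L_{k+1}=A_k^2L_k,\qquad H_k=C_1A_kf_*L_k^2,\\
 F_{k+1}=F_k+1440f_*/A_k,\qquad a_{k+1}=a_k-360a_*/A_k .
\end{gather*}
If $A\ge2880$, then $F_k\le F_0+f_*$ and $a_k\ge a_0-a_*/2$. In particular
every $a_k$ is admissible. Let $\pi_k=\pi(F_k,a_k,L_k,H_k)$. We have
$\log(L_{k+1}/\ell)\le C(\log A_k)^2$, so Proposition~\ref{prop:rec} gives
\[
 \pi_{k+1}\le CA_k^{20}\pi_k^2+\exp\bigl(C(\log A_k)^2-A_k^{1/25}\bigr).
\]
If $A$ is a large absolute constant, we obtain by induction that
$\pi_k\le\exp(-A_k^{1/26})$ for all $k$.

Consider the profiles and the regions
\[
 \Phi^k_n(t)=a_kt-H_k-2^{-k}f_*n^2,\qquad
 \mathcal R_k=[-L_{k+3},L_{k+3}]\times[0,T(L_{k+2})].
\]
We have $F+\Delta\Phi^k\ge F_k$, and $\mathcal R_k$ is covered by $CA_k^{14}$
$L_k$-boxes. By Remark~\ref{rem:shear} and the Borel--Cantelli lemma, there is
almost surely a $k_0$ such that $\Phi^k$ is $(2L_k,H_k)$-protected on
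$\mathcal R_k$, at force $F$, for all $k\ge k_0$.

These profiles are nested. Indeed, for $|n|\ge L_{k+3}$ and
$0\le t\le T(L_{k+2})$, we get from \eqref{eq:scal} and
$H_{k+1}\le f_*L_{k+2}^2$ that
\begin{equation}\label{eq:nest}
 \Phi^{k+1}_n(t)-\Phi^k_n(t)\ge
 f_*L_{k+2}^2\bigl(2^{-k-1}A_{k+2}^4-2\bigr)\ge0 .
\end{equation}

For $K\ge k_0$, let $h^K$ be the following modification of $h$. At the sites
$|n|>L_{K+3}$ the height starts from the level $a_*T(L_{K+2})$, and the outcome
of each update is replaced by its maximum with this level. The other sites
start from $0$ and obey \eqref{eq:update}. Then $h^K$ is a supersolution, and
$h^K(0)\ge0\ge\Phi^k(0)+H_k$ for every $k$.

By construction $h^K\ge\Phi^K$ for $|n|>L_{K+3}$ and $t\le T(L_{K+2})$. So
Lemma~\ref{lem:contact} gives $h^K>\Phi^K$ on $\mathcal R_K$. Suppose now that
$h^K>\Phi^{k+1}$ on $\mathcal R_{k+1}$, with $k\ge k_0$. By \eqref{eq:nest} we
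have $h^K\ge\Phi^k$ for $L_{k+3}<|n|\le L_{k+3}+2L_k$ and $t\le T(L_{k+2})$.
Lemma~\ref{lem:contact} then gives $h^K>\Phi^k$ on $\mathcal R_k$. By downward
induction this holds for all $k_0\le k\le K$.

For fixed $t$ we have $h_0^K(t)=h_0(t)$ when $K$ is large, because on both
sides of the origin there are sites whose clock is silent during $[0,t]$.
Therefore
\[
 h_0(t)>a_kt-H_k\qquad\text{for all $k\ge k_0$ and $t\le T(L_{k+2})$}.
\]
If in addition $t\ge T(L_{k+1})$, then $H_k/t\le C_1a_*A_k^{-3}$. This tends to
zero as $k\to\infty$, and the claim follows.
\end{proof}

From now on $A$ is the constant of Proposition~\ref{prop:vel}. By translation
invariance it is enough to prove Theorem~\ref{th:creep} for $n=0$.

\subsection{Lower bound}

Given $0<F<1$, take $D=1$ and $\ell=\lceil((A+3)/F)^{3/4}\rceil$. Then
$F\ge(A+3)f_*$. By Proposition~\ref{prop:drive}, the hypothesis of
Proposition~\ref{prop:vel} holds with $F_0=Af_*$ and $a_0=a_*$. Hence, almost
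surely,
\[
 \liminf_{t\to\infty}\frac{h_0(t)}t\ge\frac{a_*}2\ge\frac12e^{-\ell^{1/3}}
 \ge e^{-CF^{-1/4}}.
\]

\subsection{Upper bound}

Let $D$ and $\ell_0$ be given by Proposition~\ref{prop:pin} for our value of
$A$. Take $F$ so small that $\ell=\lfloor F^{-3/4}\rfloor\ge\ell_0$. The
hypothesis of Proposition~\ref{prop:vel} then holds with $F_0=-Af_*$ and
$a_0=-a_*$. Moreover $-F\ge-f_*\ge F_0+3f_*$.

Reflect the environment by $(x,y)\mapsto(-x,-y)$ and replace each mark $U$ by
$1-U$. By Proposition~\ref{prop:known}(2) this preserves $\PP$, so $-h$ has the
law of the dynamics at force $-F$. Applying Proposition~\ref{prop:vel} to $-h$
we get, almost surely,
\[
 \limsup_{t\to\infty}\frac{h_0(t)}t\le\frac32a_*
 =\frac32\,\ell^{2/3}e^{-D\ell^{1/3}}\le e^{-cF^{-1/4}}
\]
for all sufficiently small $F$. This completes the proof of
Theorem~\ref{th:creep}. \qed

\end{document}
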